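\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{notn}{Notation}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\Db}{\mathscr{D}^b}
\newcommand{\Dsg}{\mathscr{D}^{\rm gr}_{\rm sg}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
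\newcommand{\gr}{\operatorname{gr}}

\title[Faithful K\"ahler monodromy]{Koszul duality and faithful K\"ahler monodromy on Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all relations between the spherical twist in the structure sheaf of a Calabi-Yau manifold and the tensor product with an ample, globally generated line bundle. Modulo shifts these two autoequivalences generate a free group, unless the section ring is a hypersurface ring. In that case Kontsevich's periodicity relation is the only relation, apart from one commutation relation for double covers of projective space. It follows that the fundamental group of the stringy K\"ahler moduli space acts faithfully on the derived category of every smooth Calabi-Yau complete intersection in projective space, in every dimension. We also determine the group for twelve of the thirteen hypergeometric families of threefolds. Six of these have arithmetic monodromy, and for them we obtain cohomologically trivial autoequivalences of positive entropy.
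\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Two lines of work in mirror symmetry form the background of this paper. One is Kontsevich's proposal, developed in \cite{Ho99,ST01,CK08}, that the monodromy of the family mirror to a Calabi-Yau manifold $X$ lifts to autoequivalences of the derived category $\Db(X)$. The other is the computation of hypergeometric monodromy groups in \cite{BT14,SV14,Si15}. For a complete intersection, the stringy K\"ahler moduli space is a sphere with three special points. The loop around the large volume point acts by the tensor product with $\CO_X(1)$, and the loop around the conifold point acts by the spherical twist in $\CO_X$. The basic question about this action is whether it is faithful. We answer it here, and more generally we find all relations between these two functors for any Calabi-Yau manifold with a globally generated polarization. We then use the answer to measure how much is lost in passing from the derived category to cohomology.

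The question has so far been accessible in two situations. The first is that of elliptic curves and of K3 surfaces of Picard rank one, where the whole autoequivalence group is known \cite{BB17}. The second is that of thin monodromy. Brav and Thomas \cite{BT14} showed that seven of the fourteen hypergeometric groups listed in \cite{DM06} are free or amalgamated products, and for these the answer can be read off from cohomology. Groups of rank six are studied in \cite{BDN21,RTTW26}. Cohomology cannot decide the question in even dimension, where the square of a spherical twist acts trivially on it. Nor can it do so for the remaining seven groups of \cite{DM06}, which are arithmetic \cite{SV14,Si15}. There are also purely categorical freeness theorems, for two spherical twists \cite{Ke14} and for configurations of spherical objects with vanishing products \cite{Li17,Ki21}, but their hypotheses do not hold here. To our knowledge, no case of dimension at least three was known in which the answer is invisible in cohomology.

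\subsection{General results}

A \emph{Calabi-Yau manifold} will be a smooth connected complex projective variety $X$ of dimension $n\geq 1$ with $\omega_X\cong\CO_X$ and $H^i(X,\CO_X)=0$ for $0<i<n$. Let $L$ be an ample line bundle on $X$ and let
\[
R=\bigoplus_{m\geq 0}H^0(X,L^m)
\]
be its section ring. It is called a \emph{hypersurface ring of degree $d$} if its minimal presentation as a graded algebra has a single relation, of degree $d$.

Let $\sL$ denote the tensor product with $L$, and let $\sT$ denote the Seidel-Thomas twist in $\CO_X$, defined by the exact triangles
\[
\dR\Gamma(X,G)\otimes\CO_X\longrightarrow G\longrightarrow \sT(G).
\]
Set $\Phi=\sT\circ\sL$, and let
\[
\sG(X,L)\subset \Aut\Db(X)/\langle[1]\rangle
\]
be the subgroup generated by $\sL$ and $\sT$, or equivalently by $\sL$ and $\Phi$. The main result is the following.

\begin{thm}\label{mainthm}
Let $X$ be a Calabi-Yau manifold and let $L$ be ample and globally generated.
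\begin{enumerate}[label=(\roman*)]
\item If $R$ is not a hypersurface ring, then $\sG(X,L)$ is the free group on $\sL$ and $\Phi$.
\item If $R$ is a hypersurface ring of degree $d$ and $c_1(L)^n\geq 3$, then
\[
\sG(X,L)=\langle \sL,\Phi\mid \Phi^d=1\rangle\cong \IZ*\IZ/d.
\]
\item In the remaining case $L$ defines a double cover $X\to\IP^n$, the element $\Phi^{n+1}$ is the covering involution, and
\[
\sG(X,L)=\langle \sL,\Phi\mid \Phi^{2n+2}=1,\ \Phi^{n+1}\sL=\sL\Phi^{n+1}\rangle.
\]
\end{enumerate}
\end{thm}

The relations appearing in the theorem are known. In particular $\Phi^d\cong[2]$ was predicted by Kontsevich and is proven for weighted hypersurfaces in \cite{CK08}. What is new is that there are no others.

Now let $X\subset\IP^{n+c}$ be a smooth complete intersection of degrees $d_1,\ldots,d_c\geq 2$ with $\sum d_i=n+c+1$. Its stringy K\"ahler moduli space $\CM_K$ is a sphere with the large volume and conifold points removed. We use the convention that the third special point is an orbifold point of order $d_1$ if $c=1$, and a puncture if $c\geq 2$. Thus $\pi_1(\CM_K)$ is $\IZ*\IZ/d_1$ in the first case and $\IZ*\IZ$ in the second.

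\begin{cor}\label{cicor}
For every smooth Calabi-Yau complete intersection $X$ in projective space, the monodromy homomorphism
\[
\pi_1(\CM_K)\longrightarrow \Aut\Db(X)/\langle[1]\rangle,
\]
which sends the large volume and conifold loops to $\sL$ and $\sT$, is injective.
\end{cor}

\subsection{Results for threefolds and hypergeometric families}

In dimension three, global generation can be replaced by a numerical condition.

\begin{thm}\label{threefoldthm}
Let $X$ be a Calabi-Yau threefold and let $L$ be ample with $h^0(L)\geq 3$. Suppose that $(c_1(L)^3,h^0(L))$ is not one of the pairs $(5,5)$, $(3,4)$, $(2,4)$, $(1,3)$. Then $\sG(X,L)$ is the free group on $\sL$ and $\Phi$.
\end{thm}

All four exceptions are needed, since they are realized by weighted hypersurfaces. Some lower bound on $h^0(L)$ is needed as well. Indeed, by \cite{ST01} the twists $\sT$ and $\sL\sT\sL^{-1}$ commute if $h^0(L)=0$ and satisfy the braid relation if $h^0(L)=1$.

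Thirteen of the fourteen hypergeometric groups come from smooth weighted complete intersections. These will be denoted by their degrees and polarized by $L=\CO_X(1)$.

\begin{cor}\label{thirteencor}
The group $\sG(X,L)$ is
\begin{itemize}
\item $\IZ*\IZ/5$ for $X_5$, and $\IZ*\IZ/6$ for $X_6$;
\item $(\IZ\times\IZ/2)*_{\IZ/2}\IZ/d$ for $X_d$ with $d=8,10$;
\item $\IZ*\IZ$ for $X_{2,4}$, $X_{3,3}$, $X_{2,2,3}$, $X_{2,2,2,2}$, $X_{2,6}$, $X_{3,4}$, $X_{4,4}$ and $X_{4,6}$.
\end{itemize}
\end{cor}

The thirteenth family, $X_{6,6}\subset\IP(1,1,2,2,3,3)$, has $h^0(L)=2$. Our criterion does not apply to it, and this case is left open.

Six of the families in Corollary \ref{thirteencor} have arithmetic monodromy. For them the categorical and cohomological actions are very different.

\begin{cor}\label{torellicor}
Let $X$ be a smooth member of one of the families $X_6$, $X_{10}$, $X_{3,3}$, $X_{3,4}$, $X_{4,4}$, $X_{4,6}$. Then $\Aut\Db(X)$ contains a free group of infinite rank which acts trivially on $H^*(X,\IQ)$. This free group contains an element of positive categorical entropy.
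\end{cor}

In particular the Gromov-Yomdin type equality proposed in \cite{KT19} fails on these threefolds. Counterexamples on Calabi-Yau manifolds of even dimension were found in \cite{Fa18,Ou20}.

\medskip
\textbf{Plan of the paper}. As in \cite{BT14,Ke14,Li17}, the proof is a form of Klein's ping-pong argument. Here the two sets are defined by factorization of morphisms. One consists of the objects through which a nonzero map $L^{-1}\to\CO_X$ factors, and the other of those through which a nonzero map $\CO_X\to L^{-1}[n]$ factors. Section \ref{factsect} shows, using Serre duality, that a power of an autoequivalence carries one set into the other as soon as certain triple products are nonzero. Section \ref{algsect} identifies these products. For $\sL$ they lie in the integral domain $R$. For $\Phi$ they lie in the Koszul dual algebra $\Ext_R(\IC,\IC)$, where they are controlled by the Poincar\'e-Birkhoff-Witt theorem. The outcome is a numerical criterion, Theorem \ref{criterion}, which is applied to globally generated polarizations in Section \ref{ggsect} and to threefolds in Section \ref{threesect}. Appendix \ref{background} records the facts about graded rings used in the proof.

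\section{Factorization of morphisms in Calabi-Yau categories}\label{factsect}

The only property of $\Db(X)$ used in this section is Serre duality.

\begin{notn}
A \emph{graded morphism} $E\to F$ is an element of $\Hom(E,F[r])$ for some $r\in\IZ$, and $\Hom^*(E,F)$ is the direct sum of these spaces. Shifts will be omitted when graded morphisms are composed. We write $E\sim F$ if $F$ is isomorphic to a shift of $E$.
\end{notn}

Since $\omega_X\cong\CO_X$, Serre duality has the following consequence.
\begin{equation}\label{eq:serre}
\begin{gathered}
\text{For every nonzero graded morphism $f:E\to F$ there is}\\
\text{a graded morphism $\lambda:F\to E$ with $\lambda f\neq 0$ and $f\lambda\neq 0$.}
\end{gathered}
\end{equation}
Indeed, one can choose $\lambda$ so that the Serre trace of $\lambda f$ is nonzero, and the trace of $f\lambda$ agrees with it up to sign.

\subsection{Intervals}

\begin{defi}
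For objects $E,F$ of $\Db(X)$, the \emph{interval} $[E,F]$ is the class of objects $G$ for which there are graded morphisms $E\to G\to F$ with nonzero composition.
\end{defi}

The interval $[E,F]$ is closed under isomorphisms and shifts, and it is unchanged if $E$ or $F$ is shifted. An autoequivalence $\Psi$ maps $[E,F]$ onto $[\Psi E,\Psi F]$.

Fix an autoequivalence $\Psi$ and an object $E$, and set $E_j=\Psi^jE$ for $j\in\IZ$.

\begin{defi}\label{gooddef}
An integer $m\geq 1$ is \emph{good} for $(\Psi,E)$ if the following two conditions hold.
\begin{enumerate}[label=(\alph*)]
\item For every nonzero graded morphism $a:E_m\to E_{m+1}$ there are graded morphisms $b,z$ such that the composition
\[
E_0\xrightarrow{\ b\ }E_1\xrightarrow{\ z\ }E_m\xrightarrow{\ a\ }E_{m+1}
\]
is nonzero.
\item For every nonzero graded morphism $a:E_0\to E_1$ there are graded morphisms $z,b$ such that the composition
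\[
E_0\xrightarrow{\ a\ }E_1\xrightarrow{\ z\ }E_m\xrightarrow{\ b\ }E_{m+1}
\]
is nonzero.
\end{enumerate}
\end{defi}

The key observation is that good powers of $\Psi$, of either sign, move an interval into the opposite one.

\begin{lem}\label{keylem}
If $m$ is good for $(\Psi,E)$, then both $\Psi^m$ and $\Psi^{-m}$ map $[E_0,E_1]$ into $[E_1,E_0]$.
\end{lem}

\begin{proof}
Let $G\in[E_0,E_1]$. Then some nonzero graded morphism $a:E_m\to E_{m+1}$ factors through $\Psi^mG$. Choose $b,z$ as in condition (a). By \eqref{eq:serre} there is $\lambda:E_{m+1}\to E_0$ with $\lambda azb\neq 0$. Hence
\[
\lambda a z:E_1\longrightarrow E_0
\]
is nonzero. It factors through $\Psi^mG$ because $a$ does. Therefore $\Psi^mG\in[E_1,E_0]$.

For the negative power, take a nonzero graded morphism $a:E_0\to E_1$ which factors through $G$, and choose $z,b$ as in condition (b). By \eqref{eq:serre} there is $\lambda:E_{m+1}\to E_0$ with $bza\lambda\neq 0$. Hence
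\[
za\lambda:E_{m+1}\longrightarrow E_m
\]
is nonzero and factors through $G$. Thus $G\in[E_{m+1},E_m]$, and applying $\Psi^{-m}$ gives $\Psi^{-m}G\in[E_1,E_0]$.
\end{proof}

\subsection{Alternating words}

\begin{prop}\label{wordprop}
Let $E,F$ be objects and let $\Psi_1,\Psi_2$ be autoequivalences with $\Psi_1E\sim F$ and $\Psi_2F\sim E$. Consider a composition
\[
W=\Psi_2^{j_0}\,\Psi_1^{k_1}\,\Psi_2^{j_1}\cdots\Psi_1^{k_r}\,\Psi_2^{j_r},\qquad r\geq 0,
\]
in which every $|k_i|$ is good for $(\Psi_1,E)$ and every $|j_i|$ is good for $(\Psi_2,F)$. Then $W$ maps $[F,E]$ into $[E,F]$.
\end{prop}

\begin{proof}
By Lemma \ref{keylem}, each factor $\Psi_2^{j_i}$ maps $[F,E]$ into $[E,F]$, and each factor $\Psi_1^{k_i}$ maps $[E,F]$ into $[F,E]$.
\end{proof}

The two intervals are not disjoint, so the usual ping-pong lemma does not apply. It will be enough to find one object of $[F,E]$ which lies outside $[E,F]$.

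\section{The section ring and its Koszul dual}\label{algsect}

In this section $X$ is a Calabi-Yau manifold and $L$ is ample with $h^0(L)\geq 2$. Proposition \ref{wordprop} will be applied to
\begin{equation}\label{eq:data}
E=L^{-1},\qquad F=\CO_X,\qquad \Psi_1=\sL,\qquad \Psi_2=\Phi^{-1}.
\end{equation}
Clearly $\Psi_1E\cong F$. Since $\sT(\CO_X)\cong\CO_X[1-n]$, one also has
\begin{equation}\label{eq:phiinv}
\Phi^{-1}(\CO_X)\cong L^{-1}[n-1],
\end{equation}
so that $\Psi_2F\sim E$.

\subsection{The large volume monodromy}

First, the two intervals are distinguished by points.

\begin{lem}\label{pointlem}
\begin{enumerate}[label=(\roman*)]
\item Every object of $[L^{-1},\CO_X]$ has support equal to $X$.
\item If $p\in X$ is not a base point of $L$, then $\CO_p\in[\CO_X,L^{-1}]$.
\end{enumerate}
\end{lem}

\begin{proof}
By Kodaira vanishing, a nonzero graded morphism $L^{-1}\to\CO_X$ is a nonzero section of $L$. It is an isomorphism at the generic point of $X$. Any object through which it factors is therefore nonzero at the generic point, which proves (i).

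For (ii), choose a section $u$ of $L$ with $u(p)\neq 0$. The composition $L^{-1}\xrightarrow{u}\CO_X\to\CO_p$ is nonzero. By \eqref{eq:serre} it remains nonzero after composing with some $\lambda:\CO_p\to L^{-1}$. In particular $\CO_X\to\CO_p\xrightarrow{\lambda}L^{-1}$ is nonzero.
\end{proof}

\begin{lem}\label{Lgood}
Every $m\geq 1$ is good for $(\sL,L^{-1})$.
\end{lem}

\begin{proof}
In both conditions of Definition \ref{gooddef}, the morphism $a$ is a nonzero section of $L$. Take $b=a$ and $z=a^{m-1}$. The composition is $a^{m+1}$, which is nonzero since $X$ is integral.
\end{proof}

\subsection{The monodromy at the third point}

Let $1,1,w_1,\ldots,w_s$ be the degrees of a minimal system of homogeneous generators of $R$. Two generators of degree one have been singled out, and some of the $w_i$ may also equal one. Define
\begin{equation}\label{eq:sigma}
\Sigma=\Big\{\sum_{i\in I}w_i\ :\ I\subset\{1,\ldots,s\}\Big\}.
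\end{equation}
The empty sum is allowed, so $0\in\Sigma$.

\begin{prop}\label{Phigood}
Let $d$ be the degree of a minimal relation of $R$. If $m-1\in\Sigma+d\,\IZ_{\geq 0}$, then $m$ is good for $(\Phi^{-1},\CO_X)$.
\end{prop}

\begin{proof}
Set $S_j=\Phi^{-j}\CO_X$, and let
\[
B=\bigoplus_{l\geq 0}B_l,\qquad B_l=\Ext^*_{\gr R}(\IC,\IC(-l)),
\]
be the Yoneda algebra of $R$. The index $l$ will be called the weight. By Theorem \ref{orlovthm} and Lemmas \ref{shiftlem} and \ref{injlem}, there are injective linear maps
\begin{equation}\label{eq:Binj}
B_{j-i}\longrightarrow\Hom^*(S_i,S_j),\qquad i\leq j,
\end{equation}
which preserve cohomological degree and send Yoneda products to compositions. For $j=i+1$ the map is bijective. Indeed, $B_1=R_1^*$, while by \eqref{eq:phiinv} the target has the dimension of $H^*(X,L^{-1})$, namely $h^0(L)$.

It therefore suffices to show that for every nonzero $\theta\in B_1$ there are $\theta'\in B_1$ and a homogeneous $z\in B_{m-1}$ with
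\begin{equation}\label{eq:triple}
\theta z\theta'\neq 0,\qquad \theta' z\theta\neq 0.
\end{equation}

By Theorem \ref{pbwthm}, $B$ is the enveloping algebra of a graded Lie algebra $\pi$, and $B_1$ is the weight one part of $\pi^1$. Since $\dim B_1\geq 2$, the element $\theta$ can be completed to a homogeneous basis
\[
\theta,\ \theta',\ \eta_1,\ldots,\eta_s
\]
of $\pi^1$, where $\theta'$ has weight one and $\eta_i$ has weight $w_i$. Moreover $\pi^2$ contains a nonzero element $\chi$ of weight $d$. Write $m-1=w_{i_1}+\cdots+w_{i_t}+kd$ with $i_1<\cdots<i_t$ and $k\geq 0$, and set
\[
z=\eta_{i_1}\cdots\eta_{i_t}\,\chi^k .
\]
Each product in \eqref{eq:triple} is then an ordered monomial, for a suitable ordering of a homogeneous basis of $\pi$, and no odd basis element is repeated in it. Both are nonzero by the Poincar\'e-Birkhoff-Witt theorem.
\end{proof}

\subsection{A numerical criterion}

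The preceding results combine as follows.

\begin{thm}\label{criterion}
Let $X$ be a Calabi-Yau manifold and let $L$ be ample with $h^0(L)\geq 2$.
\begin{enumerate}[label=(\roman*)]
\item If $R$ has a minimal relation of degree $d$ and $\{0,\ldots,d-1\}\subset\Sigma$, then $\sG(X,L)$ is free on $\sL$ and $\Phi$.
\item If $R$ is a hypersurface ring of degree $d$ and $\{0,\ldots,d-2\}\subset\Sigma$, then
\[
\sG(X,L)=\langle\sL,\Phi\mid\Phi^d=1\rangle.
\]
\item Suppose $R=Q[y]/(y^2-g)$, where $Q$ is a graded polynomial ring, $g\in Q$, and $y$ has degree $e\geq 2$. If $\{0,\ldots,e-2\}\subset\Sigma$, then
\[
\sG(X,L)=\langle\sL,\Phi\mid\Phi^{2e}=1,\ \Phi^e\sL=\sL\Phi^e\rangle.
\]
\end{enumerate}
\end{thm}

\begin{proof}
In each case let $\widetilde\sG$ be the abstract group with the stated presentation. The relations hold in $\sG(X,L)$ by Lemma \ref{periodlem}, so there is a surjection $\widetilde\sG\to\sG(X,L)$. It has to be shown that it is injective.

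Let $H\subset\widetilde\sG$ be generated by $\sL$ in cases (i) and (ii), and by $\sL$ and $\Phi^e$ in case (iii). No nonzero power of $\sL$ is a shift. In case (iii), $\Phi^e$ acts up to shift by the involution $\iota:y\mapsto -y$ of $X$. This involution is nontrivial, since it changes the sign of the rational function $y/u^e$ for $0\neq u\in R_1$. Hence $\sL^k\Phi^e$ moves the structure sheaf of a general point. It follows that $H$ maps injectively to $\sG(X,L)$. Note also that $H$ permutes, up to shift, the sheaves $\CO_p$ with $p$ outside the base locus of $L$.

Every element of $\widetilde\sG\setminus H$ can be written as $\sL^{k_0}Wh$, with $k_0\in\IZ$, $h\in H$ and
\[
W=\Phi^{j_0}\,\sL^{k_1}\,\Phi^{j_1}\cdots\sL^{k_r}\,\Phi^{j_r},\qquad r\geq 0.
\]
Here $k_1,\ldots,k_r$ are nonzero, and the $j_i$ are nonzero in case (i), lie in $\{1,\ldots,d-1\}$ in case (ii), and lie in $\{1,\ldots,e-1\}$ in case (iii). By Lemma \ref{Lgood} and Proposition \ref{Phigood}, all $|k_i|$ with $i\geq 1$ and all $|j_i|$ are good for the data \eqref{eq:data}. Proposition \ref{wordprop} then shows that $W$ maps $[\CO_X,L^{-1}]$ into $[L^{-1},\CO_X]$.

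Let $p$ be a point outside the base locus. By Lemma \ref{pointlem}, the object $\sL^{k_0}Wh(\CO_p)$ has support equal to $X$. In particular $\sL^{k_0}Wh$ is not a shift.
\end{proof}

\begin{rmk}
The proof gives slightly more. An element of $\sG(X,L)$ outside $H$ sends a general point to a complex supported on all of $X$. Hence $H$ is exactly the intersection of $\sG(X,L)$ with the subgroup generated by automorphisms of $X$ and line bundles.
\end{rmk}

\section{Globally generated polarizations}\label{ggsect}

\subsection{Artinian reduction}

Suppose $L$ is ample and globally generated. Then $n+1$ general sections of $L$ have no common zero, so they form a homogeneous system of parameters of $R$. They form a regular sequence since $R$ is Cohen-Macaulay. Let $\bar R$ be the quotient of $R$ by these sections.

As $R$ is Gorenstein with $\omega_R\cong R$, the algebra $\bar R$ is Artinian Gorenstein with socle in degree $n+1$. Its dimension is $c_1(L)^n$. A minimal system of generators of $R$ consists of the $n+1$ sections together with lifts of minimal generators $y_1,\ldots,y_t$ of $\bar R$, and the minimal relations of $R$ and $\bar R$ have the same degrees. Let $e_i=\deg y_i$. Then the integers $w_i$ in \eqref{eq:sigma} are
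\begin{equation}\label{eq:weights}
\underbrace{1,\ldots,1}_{n-1},\ e_1,\ldots,e_t .
\end{equation}
One has $t\geq 1$, and $R$ is a hypersurface ring if and only if $t=1$.

\begin{lem}\label{nogaplem}
If $t\geq 2$, then $R$ has a minimal relation of some degree $d$ with $\{0,\ldots,d-1\}\subset\Sigma$.
\end{lem}

\begin{proof}
Let $\bar{\mathfrak m}$ be the maximal ideal of $\bar R$. The socle has dimension one and $t\geq 2$, so $\bar{\mathfrak m}^2\neq 0$. The socle is contained in every nonzero ideal, hence in $\bar{\mathfrak m}^2$. Thus no $y_i$ has degree $n+1$, and $e_i\leq n$ for all $i$.

The subset sums of the first $n-1$ entries of \eqref{eq:weights} are $0,\ldots,n-1$. Since $e_1,e_2\leq n$, adjoining these two entries creates no gaps. Therefore
\[
\{0,\ldots,n+e_1\}\subset\{0,\ldots,n-1+e_1+e_2\}\subset\Sigma .
\]
On the other hand, some power of $y_1$ has degree greater than $n+1$ and at most $n+1+e_1$, and this power vanishes in $\bar R$. Hence there is a minimal relation of degree $d\leq n+1+e_1$.
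\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}

Part (i) follows from Lemma \ref{nogaplem} and Theorem \ref{criterion}(i).

Suppose $t=1$. Then $\bar R=\IC[y]/(y^r)$ with $r=c_1(L)^n\geq 2$, and $e=\deg y$ satisfies $(r-1)e=n+1$. The ring $R$ is a hypersurface ring of degree $d=re=n+1+e$.

If $r\geq 3$, then $e\leq (n+1)/2\leq n$. By \eqref{eq:weights},
\[
\Sigma=\{0,\ldots,n-1+e\}=\{0,\ldots,d-2\},
\]
and part (ii) follows from Theorem \ref{criterion}(ii).

If $r=2$, then $e=n+1$. After completing the square, $R=Q[y]/(y^2-g)$, where $Q$ is the polynomial ring on the $n+1$ sections. Thus $X$ is a double cover of $\IP^n$. Since $\{0,\ldots,n-1\}\subset\Sigma$, part (iii) follows from Theorem \ref{criterion}(iii) and Lemma \ref{periodlem}.
\hfill$\Box$

\subsection{Proof of Corollary \ref{cicor}}

Take $L=\CO_X(1)$. Then $R$ is the homogeneous coordinate ring of $X$, and it has $c$ minimal relations. If $c\geq 2$, Theorem \ref{mainthm}(i) applies. If $c=1$, then $c_1(L)^n=d_1=n+2\geq 3$, and Theorem \ref{mainthm}(ii) applies.
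\hfill$\Box$

\section{Calabi-Yau threefolds}\label{threesect}

\subsection{Proof of Theorem \ref{threefoldthm}}

Set $\delta=c_1(L)^3$ and $h=h^0(L)\geq 3$. Riemann-Roch and Kodaira vanishing give $\dim R_m=\frac{m^3-m}{6}\,\delta+mh$ for $m\geq 1$. In particular
\[
\dim R_2=\delta+2h,\qquad \dim R_3=4\delta+3h,\qquad \dim R_4=10\delta+4h .
\]
Let $d\geq 2$ be the least degree of a relation of $R$, and let $g_i$ be the number of minimal generators of degree $i$. By Theorem \ref{criterion}(i), it suffices to show that $\{0,\ldots,d-1\}\subset\Sigma$.

Since $h\geq 3$, one has $0,1\in\Sigma$. This settles the case $d=2$.

Suppose $d\geq 3$. Then
\[
g_2=\delta+2h-\binom{h+1}{2}.
\]
If $h\geq 4$ then $2\in\Sigma$. If $h=3$ then $g_2=\delta\geq 1$, and again $2\in\Sigma$. This settles the case $d=3$.

Suppose $d\geq 4$. Then
\[
0\leq g_3=4\delta+3h-\binom{h+2}{3}-hg_2=(4-h)\Big(g_2+\frac{h(h-5)}{6}\Big).
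\]
This is impossible for $h\geq 6$. For $h=5$ it forces $g_2=0$ and $\delta=5$, which has been excluded. Two cases remain.

\begin{itemize}
\item If $h=4$, then $g_2=\delta-2$ and $g_3=0$. The values $\delta=2,3$ are excluded, so $g_2\geq 2$. The number of monomials of degree four in the generators is at least
\[
35+10g_2+\binom{g_2+1}{2}>36+10g_2=\dim R_4 .
\]
\item If $h=3$, then $g_2=\delta$ and $g_3=\delta-1$. The value $\delta=1$ is excluded, so $\delta\geq 2$. The number of monomials of degree four is at least
\[
15+6\delta+\binom{\delta+1}{2}+3(\delta-1)>12+10\delta=\dim R_4 .
\]
\end{itemize}
In both cases $d=4$. Moreover the $w_i$ include both $1$ and $2$, so $3\in\Sigma$.
\hfill$\Box$

\subsection{The hypergeometric families}

The thirteen families and their invariants $(c_1(L)^3,h^0(L))$ are listed below.
\[
\begin{array}{ll@{\qquad\qquad}ll}
X_5\subset\IP^4 & (5,5) & X_{2,2,2,2}\subset\IP^7 & (16,8)\\
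X_6\subset\IP(1^4,2) & (3,4) & X_{2,6}\subset\IP(1^5,3) & (4,5)\\
X_8\subset\IP(1^4,4) & (2,4) & X_{3,4}\subset\IP(1^5,2) & (6,5)\\
X_{10}\subset\IP(1^3,2,5) & (1,3) & X_{4,4}\subset\IP(1^4,2^2) & (4,4)\\
X_{2,4}\subset\IP^5 & (8,6) & X_{4,6}\subset\IP(1^3,2^2,3) & (2,3)\\
X_{3,3}\subset\IP^5 & (9,6) & X_{6,6}\subset\IP(1^2,2^2,3^2) & (1,2)\\
X_{2,2,3}\subset\IP^6 & (12,7) & &
\end{array}
\]

\begin{proof}[Proof of Corollary \ref{thirteencor}]
The hypersurfaces $X_5$, $X_6$ and $X_8$ are covered by Theorem \ref{mainthm}. For $X_{10}$ one has $R=Q[y]/(y^2-g)$ with $e=5$, and the $w_i$ are $1,2,5$. Thus $\{0,1,2,3\}\subset\Sigma$, and Theorem \ref{criterion}(iii) applies. The other eight families in the statement are covered by Theorem \ref{threefoldthm}.
\end{proof}

For $X_{6,6}$ the $w_i$ are $2,2,3,3$. Hence $1\notin\Sigma$, and Proposition \ref{Phigood} gives no control over the syllables $\Phi^{\pm 2}$.

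\subsection{Cohomologically trivial autoequivalences}

Let $X$ belong to one of the six families in Corollary \ref{torellicor}, and let $\rho$ denote the action of autoequivalences on $H^*(X,\IQ)$. Both $\sL$ and $\sT$ act trivially on the odd cohomology. On the even cohomology they generate the hypergeometric monodromy group $M$ of the mirror family \cite{Ho99,DM06}. By \cite{SV14,Si15}, $M$ is an arithmetic subgroup of ${\rm Sp}_4(\IQ)$ in these six cases. In particular it contains a unipotent subgroup isomorphic to $\IZ^3$.

\begin{proof}[Proof of Corollary \ref{torellicor}]
Let $F\subset\Aut\Db(X)$ be generated by the twists $\sT_j=\Phi^{-j}\sT\Phi^j$. By Lemma \ref{periodlem}, $\sT_j$ depends only on $j$ modulo $6$ for $X_6$, and modulo $5$ for $X_{10}$. Let $j$ run over these residues in these two cases, and over $\IZ$ in the other four. By Corollary \ref{thirteencor}, the $\sT_j$ generate $F$ freely.

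The subgroup $\rho(F)\subset M$ is normal with cyclic quotient, so it contains a copy of $\IZ^2$. Hence $K=\ker(\rho|_F)$ is a nontrivial normal subgroup of infinite index in the free group $F$. Such a subgroup is free of infinite rank. This proves the first claim.

For the second claim, write $\hom(G,G')=\dim\Hom^*(G,G')$, which is symmetric by Serre duality. Write $\sT_E$ for the twist in a spherical object $E$, and recall from \cite{ST01} that $\sT_{gE}\cong g\sT_Eg^{-1}$ for any autoequivalence $g$.

Choose $1\neq g\in K$ and set $E=g(\CO_X)$. Since $\rho(\sT)$ has infinite order, $g$ is not a power of $\sT$. Hence $\sT_E=g\sT g^{-1}$ does not commute with $\sT$ in the free group $F$. Consequently $E\not\sim\CO_X$ and $\hom(\CO_X,E)\neq 0$. As $\chi(\CO_X,E)=\chi(\CO_X)=0$, it follows that $\hom(\CO_X,E)\geq 2$.

Let $E'=\sT_E(\CO_X)$. The composition map
\[
\Hom^*(E,\CO_X)\otimes\Hom^*(\CO_X,E)\longrightarrow\Hom^*(\CO_X,\CO_X)
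\]
misses the identity, since $E$ is indecomposable and $E\not\sim\CO_X$. Thus it has rank at most one. Its cone computes $\Hom^*(\CO_X,E')$, so
\[
\hom(\CO_X,E')\geq\hom(\CO_X,E)^2\geq 4 .
\]
Since $\rho(\sT_E)=\rho(\sT)$, also $\rho(\sT_{E'})=\rho(\sT)$. Therefore $\psi=\sT\circ\sT_{E'}^{-1}$ belongs to $K$.

The growth of $\psi$ is now estimated with the exact triangles of the twists, as in \cite{Ke14}. Define $G_0=\CO_X$, $G_{2k+1}=\sT_{E'}^{-1}G_{2k}$ and $G_{2k+2}=\sT G_{2k+1}$. Set $s_{-1}=2$ and
\begin{align*}
s_{2k}&=\hom(E',G_{2k})=\hom(E',G_{2k+1}),\\
s_{2k+1}&=\hom(\CO_X,G_{2k+1})=\hom(\CO_X,G_{2k+2}).
\end{align*}
The triangles give $s_{i+1}\geq 4s_i-s_{i-1}$ for $i\geq 0$. Since $s_0\geq 4>s_{-1}$, induction yields $s_{i+1}\geq 3s_i$ for $i\geq 0$. Hence
\[
\hom(\CO_X,\psi^k\CO_X)=s_{2k-1}\geq 9^k,\qquad k\geq 1 .
\]
By \cite[Theorem 2.6]{DHKK14}, the categorical entropy of $\psi$ is $\lim_k\frac1k\log\hom(G,\psi^kG)$ for any split generator $G$ of $\Db(X)$. Choosing $G$ with $\CO_X$ as a direct summand shows that the entropy is at least $\log 9$.
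\end{proof}

\appendix

\section{Background results}\label{background}

\subsection{The graded singularity category}

Let $X$ be a Calabi-Yau manifold and let $L$ be ample. By Kodaira vanishing and Serre duality, $H^i(X,L^m)=0$ for $0<i<n$ and all $m$. Hence $R$ is Cohen-Macaulay of dimension $n+1$. Its graded canonical module is $\bigoplus_mH^0(X,\omega_X\otimes L^m)\cong R$. Thus $R$ is Gorenstein and
\begin{equation}\label{eq:gorenstein}
\dR\Hom_R(\IC,R)\cong\IC[-n-1],
\end{equation}
with no shift of the internal grading. Since $L$ is an ample line bundle, the category of coherent sheaves on $X$ is the quotient of the category $\gr R$ of finitely generated graded modules by the modules of finite length \cite{AZ94}.

Let $\Dsg(R)$ be the quotient of $\Db(\gr R)$ by the perfect complexes. For $G\in\Db(X)$ and $i\in\IZ$ let
\[
\dR\Gamma_{\geq i}(G)=\bigoplus_{m\geq i}\dR\Gamma(X,G\otimes L^m)\in\Db(\gr R).
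\]

\begin{thm}[Orlov \cite{Or09}]\label{orlovthm}
The functor $\dR\Gamma_{\geq 1}$ induces an equivalence $\Theta:\Db(X)\to\Dsg(R)$.
\end{thm}

The following description of $\Phi$ is well known; see \cite{KMV11,BFK12}. The proof is recalled to fix conventions.

\begin{lem}\label{shiftlem}
There is an isomorphism $\Theta\circ\Phi\cong(1)\circ\Theta$, where $(1)$ is the shift of the internal grading. Moreover $\Theta(\Phi^{-j}\CO_X)\cong\IC(-j)[-1]$ for all $j$.
\end{lem}

\begin{proof}
Let $G'=G\otimes L$ and $V=\dR\Gamma(X,G')$. The multiplication map $V\otimes R\to\dR\Gamma_{\geq 0}(G')$ is an isomorphism in internal degree zero. Its cone is therefore the cone of $V\otimes R_{\geq 1}\to\dR\Gamma_{\geq 1}(G')$. The latter is $\dR\Gamma_{\geq 1}(\sT G')$, because $\dR\Gamma_{\geq 1}(\CO_X)=R_{\geq 1}$. Since $V\otimes R$ is perfect, this gives an isomorphism
\[
\dR\Gamma_{\geq 1}(G)(1)=\dR\Gamma_{\geq 0}(G')\xrightarrow{\ \sim\ }\dR\Gamma_{\geq 1}(\Phi G)
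\]
in $\Dsg(R)$. All maps are defined on complexes, so it is natural in $G$. The second statement follows because $\Theta(\CO_X)=R_{\geq 1}\cong\IC[-1]$ in $\Dsg(R)$.
\end{proof}

\begin{lem}\label{injlem}
For $i\leq j$ the natural map
\[
\Ext^*_{\gr R}(\IC(-i),\IC(-j))\longrightarrow\Hom^*_{\Dsg(R)}(\IC(-i),\IC(-j))
\]
is injective.
\end{lem}

\begin{proof}
For $i=j$ the source is spanned by the identity, and $\IC(-i)$ is a nonzero object of $\Dsg(R)$ by Lemma \ref{shiftlem}.

Let $i<j$. A homogeneous element $f$ of the kernel factors through a bounded complex $P$ of finitely generated graded free modules. The summands $R(-l)$ with $l\leq i$ form a subcomplex $P'\subset P$. By \eqref{eq:gorenstein}, there are no nonzero graded morphisms $\IC(-i)\to R(-l)$ for $l>i$. Hence $f$ factors through $P'$. But there are no nonzero graded morphisms $R(-l)\to\IC(-j)$ for $l\leq i<j$. Therefore $f=0$.
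\end{proof}

\begin{lem}\label{periodlem}
\begin{enumerate}[label=(\roman*)]
\item If $R$ is a hypersurface ring of degree $d$, then $\Phi^d\cong[2]$.
\item Suppose $R=Q[y]/(y^2-g)$, with $Q$ a graded polynomial ring, $g\in Q$ and $\deg y=e$. Let $\iota$ be the involution $y\mapsto-y$. Then $\Phi^e\cong\iota^*[1]$. In particular $\Phi^{2e}\cong[2]$, and $\Phi^e$ commutes with $\sL$ and $\sT$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Bu21}, $\Dsg(R)$ is the stable category of graded maximal Cohen-Macaulay modules. In view of Lemma \ref{shiftlem}, part (i) is the periodicity $(d)\cong[2]$ of graded matrix factorizations \cite{Ei80,Or09}.

For (ii), a graded maximal Cohen-Macaulay module $N$ is free over $Q$. There is a functorial exact sequence
\[
0\longrightarrow\iota^*N(-e)\longrightarrow R\otimes_QN\longrightarrow N\longrightarrow 0,
\]
in which the first map is $v\mapsto y\otimes v-1\otimes yv$. The middle term is free, so $(e)\cong\iota^*[1]$ on $\Dsg(R)$. The functor $\Theta$ commutes with $\iota^*$, which gives $\Phi^e\cong\iota^*[1]$. Finally $\iota^*$ commutes with $\sL$ and $\sT$ because it preserves $L$ and $\CO_X$.
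\end{proof}

\subsection{The homotopy Lie algebra}

The following is the graded form of the theorem of Milnor-Moore, Andr\'e and Sj\"odin; see \cite[Section 10.2]{Av98}.

\begin{thm}\label{pbwthm}
Let $R$ be a finitely generated connected graded commutative $\IC$-algebra. The Yoneda algebra $\bigoplus_l\Ext^*_{\gr R}(\IC,\IC(-l))$ is the universal enveloping algebra of a graded Lie algebra $\pi=\bigoplus_{i\geq 1}\pi^i$, compatibly with the weight $l$. The space $\pi^1$ has a basis whose weights are the degrees of the minimal generators of $R$. The space $\pi^2$ has a basis whose weights are the degrees of the minimal relations.
\end{thm}

By the Poincar\'e-Birkhoff-Witt theorem, for any totally ordered homogeneous basis of $\pi$, the ordered monomials in which no element of odd cohomological degree is repeated form a basis of the Yoneda algebra.

\end{document}
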